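\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\PL}{\mathcal{PL}}
\newcommand{\VV}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[2]{\par\medskip\underline{#1 step}: #2\par\nopagebreak}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\eop}{\hfill$\square$\par\medskip}

\title{Proper actions of wreath products on $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

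\begin{document}

\maketitle

\begin{abstract}
Let $1\le p<q<\infty$. We show that if a countable group $G$ acts properly on an $L^p$-space and a countable group $H$ acts properly on an $L^q$-space, then $H\wr G$ acts properly on an $L^q$-space. One cannot take $q=p$: a cocompact lattice $G$ in $\Sp(2,1)$ acts properly on $L^{10}$, and $(\Z/2\Z)\wr G$ does not.
\end{abstract}

\section{Introduction}

An isometric action of a countable group $G$ on a Banach space is {\it proper} if $\|g\cdot 0\|\to\infty$ as $g$ leaves the finite subsets of $G$. For $1\le p<\infty$, let $\PL^p$ be the class of countable groups having a proper affine isometric action on an $L^p$-space.\footnote{Our $L^p$-spaces are real, over standard $\sigma$-finite measure spaces. An isometric action on such a space extends isometrically to the complex $L^p$-space.}

For $p\le 2$ this is the class of groups with the Haagerup property \cite{CDH}. The classes $\PL^p$ increase with $p$ \cite{MS}, and for large $p$ they contain infinite Kazhdan groups. Indeed every hyperbolic group lies in some $\PL^p$ \cite{Yu}. Lattices in $\Sp(n,1)$ lie in $\PL^p$ for $p>4n+2$ \cite{CTV}, and even for $p=4n+2$ \cite{Nis}.

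We study the behaviour of these classes under the {\it wreath product} $H\wr G=H^{(G)}\rtimes G$. Cornulier, Stalder and Valette \cite{CSV08} showed that if $G$ acts properly on a space with walls and $H$ is finite, then $H\wr G$ acts properly on a space with walls, hence on a Hilbert space. They went on to prove that $\PL^2$ is closed under wreath products \cite{CSV12}; another proof is due to Genevois \cite{Gen}. Arnt \cite{Arn} allowed $H\in\PL^q$ and obtained $H\wr G\in\PL^q$, for $q>1$ other than $4,6,8,\dots$

In all these results the acting group $G$ has the Haagerup property. The proofs use walls or measured walls on $G$, and an infinite Kazhdan group has no proper structure of this kind. Our first result removes the restriction.

\begin{Thm}\label{th1}
Let $1\le p<q<\infty$. If $G\in\PL^p$ and $H\in\PL^q$, then $H\wr G\in\PL^q$. In particular, the class of groups acting properly on an $L^p$-space for some finite $p$ is closed under wreath products.
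\end{Thm}

The case $p=1$ gives back the results on $\PL^2$ and $\PL^q$ just quoted. Since $\PL^2$ is closed under wreath products, one might expect Theorem \ref{th1} to hold with $q=p$. It does not, even for $H=\Z/2\Z$.

\begin{Thm}\label{th2}
Let $G$ be a cocompact lattice in $\Sp(n,1)$, where $2\le n\le 7$, and let $H$ be a non-trivial countable group with the Haagerup property. Then
$$G\in\PL^p\iff p\ge 4n+2,\qquad\quad H\wr G\in\PL^p\iff p>4n+2 .$$
In particular, $\PL^p$ is not closed under wreath products for $p=10,14,18,22,26,30$.
\end{Thm}

Section \ref{s1} contains the proof of Theorem \ref{th1}. In Section \ref{rig} we analyse the actions of the above lattices on $L^{4n+2}$, and in Section \ref{s2} we deduce Theorem \ref{th2}. Section \ref{cons} gives consequences for critical exponents. Among them is the exact exponent at which $\Sp(n,1)$, $2\le n\le7$, loses the fixed point property on $L^p$.

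\section{Proof of Theorem \ref{th1}}\label{s1}

Put $\Lambda=H^{(G)}$ and $\Gamma=\Lambda\rtimes G$. For $\lambda\in\Lambda$ and $S\subset G$, let $\lambda|_S\in\Lambda$ be equal to $\lambda$ on $S$ and to $1$ elsewhere. We identify $H$ with the subgroup of those $\lambda$ with $\supp(\lambda)\subset\{1\}$.

The idea is to replace a half-space of $G$ by a non-negative function on $G$, whose zero set plays the role of the opposite half-space. The construction of \cite{CSV08} can then be adapted. To produce such functions we use the following theorem of Marrakchi and de la Salle \cite[Theorem 3.3]{MS} (the function constructed there is real-valued).

\begin{quote}
{\it Let $G$ act by affine isometries on an $L^p$-space, put $\psi(g)=\|g\cdot0\|^p$, and let $r>p$. There are a measure-preserving action of $G$ on a $\sigma$-finite space $(Z,m)$ and a bounded function $h:Z\to\R$ with $\int_Z|h(g^{-1}z)-h(z)|^r\,dm=\psi(g)$ for all $g\in G$.}
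\end{quote}

Fix an action of $G$ on an $L^p$-space and apply this with some $r\in(p,q)$. Properness of $\psi$ will only be used at the end of the third step. We replace $Z$ by two copies of itself, carrying $h$ and $-h$ respectively. Then
\begin{equation}\label{eh}
\int_Z\big(h(z)-h(g^{-1}z)\big)_+^r\,dm=\psi(g),\qquad \int_Z|h(z)-h(g^{-1}z)|^r\,dm=2\psi(g).
\end{equation}

\step{1st}{A substitute for half-spaces in $G$.}

Let $Y=Z\times\R\times(0,\infty)$, with the measure $d\nu=dm(z)\,dt\,s^{r-q-2}ds$ and with $G$ acting on the first factor. (Integration over translations and scales is also the device used in \cite[Lemma 3.2]{MS}.) Put $\theta_s(a)=\min(s,a_+)$ and, for $y=(z,t,s)$ and $g\in G$,
$$u_y(g)=\theta_s\big(h(g^{-1}z)-t\big),\qquad A_y=\{g\in G:u_y(g)>0\}.$$
Thus $u_y(g)=u_{g^{-1}y}(1)$ and $A_{gy}=gA_y$. We show that for every $g\in G$
\begin{equation}\label{soft}
\int_Y|u_y(g)-u_y(1)|^q\,d\nu<\infty,\qquad \int_{\{y\,:\,g\notin A_y\}}u_y(1)^q\,d\nu\ \ge\ \frac{\psi(g)}{r(r-1)} .
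\end{equation}

Let $a>b$ be real numbers and $d=a-b$. The function $t\mapsto\theta_s(a-t)-\theta_s(b-t)$ has values in $[0,\min(s,d)]$ and integral $sd$. Since $1<r<q$, this gives
\begin{align*}
\iint|\theta_s(a-t)-\theta_s(b-t)|^q\,dt\,s^{r-q-2}ds&\le\int_0^\infty sd\,\min(s,d)^{q-1}s^{r-q-2}\,ds\\
&=\Big(\frac1{r-1}+\frac1{q-r}\Big)d^r .
\end{align*}
On the region $b\le t\le a-s$ we have $\theta_s(b-t)=0$ and $\theta_s(a-t)=s$. The integral of $\theta_s(a-t)^q$ over this region is $\int_0^d(d-s)s^{r-2}ds=d^r/(r(r-1))$. Integrating these two estimates over $Z$ and using (\ref{eh}), we obtain (\ref{soft}).

\step{2nd}{An action of $\Gamma$ on an $L^q$-space.}

Let $\widetilde Y=\{(y,\mu)\in Y\times\Lambda:\supp(\mu)\subset A_y^c\}$, with the product of $\nu$ and counting measure. The rules
$$g(y,\mu)=(gy,g\mu g^{-1}),\qquad \lambda(y,\mu)=(y,\lambda|_{A_y^c}\,\mu)\qquad(g\in G,\ \lambda\in\Lambda)$$
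define a measure-preserving action of $\Gamma$ on $\widetilde Y$. Let $\tilde u(y,\mu)$ be $u_y(1)$ if $\mu=1$, and $0$ otherwise. The translate of $\tilde u$ by $\gamma=\lambda g$ is
\begin{equation}\label{transl}
(\gamma\tilde u)(y,\mu)=\begin{cases}u_y(g)&\text{if }\mu=\lambda|_{A_y^c},\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Put $c(\gamma)=\gamma\tilde u-\tilde u$. For $g\in G$ we have $c(g)\in L^q(\widetilde Y)$ by (\ref{soft}). For $\lambda\in H$ we have $c(\lambda)=0$, because $u_y(1)\ne0$ forces $\lambda|_{A_y^c}=1$. Since $c$ is a cocycle and $G\cup H$ generates $\Gamma$, all values of $c$ lie in $L^q(\widetilde Y)$. So $\gamma\cdot v=\gamma v+c(\gamma)$ is an affine isometric action on $L^q(\widetilde Y)$.

\step{3rd}{Properness.}

{\bf Claim:} For $\gamma=\lambda g$ and $g'\in\{g\}\cup\supp(\lambda)$, we have $r(r-1)\|c(\gamma)\|^q\ge\psi(g')$.

{\bf Proof of the claim:} Suppose that $g'\notin A_y$. If $g'=g$ then $u_y(g)=0$, and if $g'\in\supp(\lambda)$ then $\lambda|_{A_y^c}\neq1$. In both cases (\ref{transl}) gives $c(\gamma)(y,1)=-u_y(1)$. The claim now follows from (\ref{soft}).

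\medskip
Assume that $\psi$ is proper, and let $H$ act properly on an $L^q$-space $E$. As in \cite{CSV12,Arn}, let $\Gamma$ act on $\ell^q(G,E)$ by $(\lambda g\cdot v)(x)=\lambda(x)\cdot v(g^{-1}x)$. For the diagonal action on the $L^q$-space $L^q(\widetilde Y)\oplus\ell^q(G,E)$ we have
$$\|\lambda g\cdot0\|^q=\|c(\lambda g)\|^q+\sum_{x\in G}\|\lambda(x)\cdot0\|^q .$$
By the claim, a bound on the first term confines $g$ and $\supp(\lambda)$ to a finite subset of $G$. A bound on the second confines the values of $\lambda$ to a finite subset of $H$. Hence the action is proper.\eop

\section{Equivariant maps at the exponent $4n+2$}\label{rig}

From now until the last paragraph of Section \ref{s2},
$$2\le n\le 7,\qquad p=4n+2,$$
and $G$ is a torsion-free cocompact lattice in $\Sp(n,1)$.

Let $X$ be the quaternionic hyperbolic space of real dimension $4n$, with curvature in $[-4,-1]$ and base point $o$. Its quaternionic structure is locally spanned by orthogonal almost complex structures $I_1,I_2,I_3=I_1I_2$. They can be chosen with $\nabla I_a=0$ at any given point. Sums over $a$ run from $1$ to $3$. Writing $(Y\wedge Z)W=\la Z,W\ra Y-\la Y,W\ra Z$, the curvature tensor is
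\begin{equation}\label{curv}
R(Y,Z)=-Y\wedge Z-\sum_aI_aY\wedge I_aZ+2\sum_a\la I_aY,Z\ra I_a ,
\end{equation}
and $\Ric=-(4n+8)$. For $\xi\in\partial X$, let $\beta_\xi$ be the Busemann function vanishing at $o$. It satisfies $|\nabla\beta_\xi|=1$, $\Delta\beta_\xi=p$ and $\nabla^2\beta_\xi\ge \la\cdot,\cdot\ra-d\beta_\xi\otimes d\beta_\xi$.

Put $v_\xi=-\nabla\beta_\xi$ and $Y\odot Z=Y\otimes Z+Z\otimes Y$. Let $\VV_\xi$ be the {\it vector space} of smooth functions $\phi$ on $X$ such that $\nabla\phi$ is orthogonal to $v_\xi,I_1v_\xi,I_2v_\xi,I_3v_\xi$ and
$$\nabla^2\phi=\nabla\phi\odot v_\xi-\sum_aI_a\nabla\phi\odot I_av_\xi .$$
Such a function is harmonic, and $\nabla|\nabla\phi|^2=2|\nabla\phi|^2v_\xi$. Hence
\begin{equation}\label{grad}
|\nabla\phi|=|\nabla\phi(o)|\exp(-\beta_\xi)\qquad(\phi\in\VV_\xi),
\end{equation}
and $|\nabla\phi|^p$ is harmonic as well. The goal of this section is the following statement.

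\begin{Prop}\label{rigid}
Let $G$ act by affine isometries on $L^p(\Omega)$. There is a $G$-equivariant map $f:X\to L^p(\Omega)$ of the form $f(x)(\omega)=f_\omega(x)$ such that, for almost every $\omega$, the function $f_\omega$ lies in $\VV_\xi$ for some $\xi\in\partial X$ depending on $\omega$.
\end{Prop}

The proof rests on a Bochner formula. Let $\phi$ be a smooth function without critical points on an open subset of $X$. Write
$$\rho=|\nabla\phi|,\qquad \nabla\phi=\rho\,e,\qquad\nabla^2\phi=\rho\,B,\qquad e_a=I_ae,\qquad B^\sharp=\sum_aI_a^{-1}BI_a ,$$
so that $B$ is a symmetric endomorphism and $\nabla\rho=\rho\,Be$. Consider the vector fields
$$U_0=(\tr B)e-Be,\qquad U_1=\sum_a\big(\la Be_a,e_a\ra e-\la Be,e_a\ra e_a\big),\qquad U_2=B^\sharp e ,$$
and put $D_i=\rho^{-p}\dv(\rho^pU_i)$. The $U_i$ do not depend on the choice of the $I_a$, and they are unchanged when $\phi$ is multiplied by a non-zero constant. With the weight $\rho^2$ in place of $\rho^p$, a combination of $U_0$ and $U_2$ gives the scalar case of Corlette's formula \cite{Cor}; see \cite{FH} for the use of such formulas with Hilbert coefficients. The additional field $U_1$ allows us to reach the exponent $4n+2$.

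Let $\HH$ be the orthogonal complement of $e,e_1,e_2,e_3$. We name the components of $B$ by
$$Be=se+\sum_aw_ae_a+h,\qquad Be_a=w_ae+\sum_{b=1}^3S_{ab}e_b-I_ah_a\qquad(h,h_a\in\HH).$$
Let $C$ be the compression of $B$ to $\HH$, and put $\sigma=\tr S$, $\tau=\tr C$ and $m=\frac13\sum_ah_a$. The function $\phi$ is {\it $p$-harmonic} if $\dv(\rho^{p-2}\nabla\phi)=0$, that is, if
\begin{equation}\label{ph}
\tr B=-(p-2)s,\qquad\text{or equivalently}\qquad (p-1)s=-(\sigma+\tau).
\end{equation}

\begin{Lem}\label{boch}
We have
\begin{align*}
D_0&=4n+8+(\tr B)^2-|B|^2+(p-2)\big(s\tr B-|Be|^2\big),\\
D_1&=12+3\la Be,B^\sharp e\ra+\sigma\tr B-\sum_a|Be_a|^2+(p-4)\big(s\sigma-|w|^2\big),\\
D_2&=12n+\la B,B^\sharp\ra+(p-2)\la Be,B^\sharp e\ra .
\end{align*}
Let $c_0=3n+12$, $c_1=-4(n^2-2n-2)$ and $c_2=5n-2$. If $\phi$ is $p$-harmonic, then
$$\mathcal Q:=-c_0D_0+c_1D_1+c_2D_2\ \ge\ 0,$$
and wherever $\mathcal Q=0$ we have $s=\tau=0$, $w=0$, $S=0$ and $h_1=h_2=h_3=h$.
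\end{Lem}

\pf Put $V=\nabla\phi$, $V_a=I_aV$ and $T=\nabla^2\phi$. We compute at a point where $\nabla I_a=0$, in an orthonormal basis $(Z_j)$. Using $(\nabla_YT)Z-(\nabla_ZT)Y=R(Y,Z)V$ and $\dv V_a=\tr(I_aT)=0$, we find
\begin{align*}
\dv(\rho^2U_0)&=\dv\big((\Delta\phi)V-TV\big)=(\Delta\phi)^2-|T|^2-\Ric(V,V),\\
\dv(\rho^4U_1)&=\sum_a\dv\big(\la TV_a,V_a\ra V-\la TV,V_a\ra V_a\big)\\
&=\sum_a\Big(\la R(V,V_a)V,V_a\ra+3\la I_aTV,TV_a\ra+\la TV_a,V_a\ra\Delta\phi-|TV_a|^2\Big),\\
\dv(\rho^2U_2)&=\dv(T^\sharp V)=\la T,T^\sharp\ra+\frac12\sum_{a,j}\la R(Z_j,I_aZ_j)V,V_a\ra .
\end{align*}
In the last line we averaged $\sum_j\la(\nabla_{Z_j}T)I_aZ_j,V_a\ra$ over the two bases $(Z_j)$ and $(I_aZ_j)$. By (\ref{curv}), $\la R(Z,I_aZ)e,e_a\ra$ equals $4$ for $Z\in\{e,e_a\}$, equals $0$ for $Z=e_b$ with $b\ne a$, and equals $2$ for unit vectors $Z\in\HH$. So the three curvature terms are $(4n+8)\rho^2$, $12\rho^4$ and $12n\rho^2$. The formulas for the $D_i$ now follow from
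$$D_i=\rho^{-k}\dv(\rho^kU_i)+(p-k)\la Be,U_i\ra .$$

Next we pass to components. We have $B^\sharp e=\sigma e-\sum_aw_ae_a-3m$. The map $B\mapsto\widehat B=\frac14(B+B^\sharp)$ is the orthogonal projection onto the endomorphisms commuting with the $I_a$. Thus $\la B,B^\sharp\ra=4|\widehat B|^2-|B|^2$, and $4\widehat Be=(s+\sigma)e+h-3m$. It follows that
\begin{align*}
|B|^2&=s^2+2|w|^2+|S|^2+2|h|^2+2\textstyle\sum_a|h_a|^2+|C|^2,\\
\la B,B^\sharp\ra&=(s+\sigma)^2+2|h-3m|^2+4|\widehat C|^2-|B|^2,\\
|Be|^2&=s^2+|w|^2+|h|^2,\\
\textstyle\sum_a|Be_a|^2&=|w|^2+|S|^2+\textstyle\sum_a|h_a|^2,\\
\la Be,B^\sharp e\ra&=s\sigma-|w|^2-3\la h,m\ra .
\end{align*}
Introduce the positive numbers
$$\delta=c_0-c_1-c_2=2(n-1)(2n-3),\qquad \kappa=2c_0-c_1-2c_2=4n^2-12n+20 .$$
Substituting the components, together with $\tr B=-(p-2)s$, we get
\begin{align*}
\mathcal Q={}&-(4n+8)c_0+12c_1+12nc_2\\
&+pc_0|h|^2-\big(9c_1+3(p+2)c_2\big)\la h,m\ra+18c_2|m|^2+\kappa\textstyle\sum_a|h_a|^2\\
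&+p\delta|w|^2+\delta|S|^2+(c_0-c_2)|C|^2+4c_2|\widehat C|^2\\
&+(p-1)c_0s^2+(c_1+pc_2)s\sigma+c_2\sigma^2 .
\end{align*}
The $c_i$ are chosen so that
$$(4n+8)c_0=12c_1+12nc_2,\qquad 9c_1+3(p+2)c_2=2pc_0,\qquad 18c_2+3\kappa=pc_0 .$$
Let $S^\circ,C^\circ,\widehat C^\circ$ be the trace-free parts of $S,C,\widehat C$. Eliminating $s$ by (\ref{ph}), we arrive at
\begin{equation}\label{sos}
\begin{split}
\mathcal Q={}&pc_0|h-m|^2+\kappa\textstyle\sum_a|h_a-m|^2+p\delta|w|^2+\delta|S^\circ|^2\\
&+(14-2n)|C^\circ|^2+4c_2|\widehat C^\circ|^2+\big(k_1\sigma^2-k_2\sigma\tau+k_3\tau^2\big),
\end{split}
\end{equation}
where
$$k_1=\frac\delta3+\frac\delta{4n+1},\qquad k_2=4n-\frac{20}{4n+1},\qquad k_3=\frac{9n+3}{2n-2}+\frac{3n+12}{4n+1}.$$
Since $n\le7$, it remains to check that $4k_1k_3>k_2^2$. For $n=2$ this reads $400/9>(52/9)^2$. In general $4k_1k_3>4(2n-3)(3n+1)$. For $n=3$ this bound is $120$, which exceeds $k_2^2=(136/13)^2$. For $n\ge4$ it exceeds $16n^2>k_2^2$.\eop

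\noindent{\it Proof of Proposition \ref{rigid}:} Let $E=L^p(\Omega)$ and let $\pi$ be the linear part of the action. By the Banach--Lamperti theorem, there is a non-singular action of $G$ on $\Omega$ such that
\begin{equation}\label{lamp}
(\pi(g)v)(\omega)=j_g(\omega)\,v(g^{-1}\omega),
\end{equation}
where $|j_g|^p$ is the Radon--Nikodym derivative of $g$. Fix $\varphi\in C_c^\infty(X)$ with $\varphi\ge0$ and $\sum_{g\in G}\varphi(g^{-1}x)=1$.

\step{1st}{There is an equivariant $f$ such that almost every $f_\omega$ is $p$-harmonic.}

Consider the families $(f_\omega)$ that belong to $L^p(\Omega;W^{1,p}(\mathcal B))$ for every ball $\mathcal B\subset X$. As $p>\dim X$, Morrey's inequality shows that the $f_\omega$ are continuous and define a continuous map $f:X\to E$. Equivariant families exist, for instance $f(x)=\sum_g\varphi(g^{-1}x)\,(g\cdot0)$. For an equivariant family, $x\mapsto\int_\Omega|\nabla f_\omega(x)|^p$ is $G$-invariant by (\ref{lamp}). Its integral against $\varphi$ is the {\it energy} of $f$.

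Take a sequence of equivariant families whose energies tend to the infimum. By Morrey's inequality, $\|g\cdot f(o)-f(o)\|=\|f(go)-f(o)\|$ is bounded along the sequence for each $g\in G$. So is $\|\pi(g)f(o)-f(o)\|$. As $G$ has property (T), its representation on $E/E^{\pi(G)}$ has no almost invariant vectors \cite[Theorem A]{BFGM}. After subtracting $\pi(G)$-invariant vectors, we may therefore assume that $f(o)$ is bounded. The sequence is then bounded in each of the reflexive spaces $L^p(\Omega;W^{1,p}(\mathcal B))$. A weak limit $f$ of a subsequence is equivariant and minimizes the energy.

For $\eta\in C_c^\infty(X)$ and $v\in E$, vary $f$ in the direction $\sum_g\eta(g^{-1}x)\pi(g)v$. Unfolding the sum gives
$$\int_\Omega v(\omega)\int_X|\nabla f_\omega|^{p-2}\la\nabla f_\omega,\nabla\eta\ra=0 .$$
Letting $\eta$ run over a countable dense family, we see that almost every $f_\omega$ is weakly $p$-harmonic. Weakly $p$-harmonic functions are $C^1$ \cite{Tol}, hence smooth away from their critical points by elliptic regularity. We apply the notation $\rho,B,U_i,D_i$ to $\phi=f_\omega$, and extend $B$, $U_i$, $D_i$ by zero where $\rho=0$.

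\step{2nd}{$\int_\Omega\int_X\varphi\,\rho^pD_i=0$ for $i=0,1,2$.}

Fix $\omega$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $\eta\in C^\infty_c(X)$ and $\eps>0$, the field $\eta\,\chi(\rho/\eps)\rho^pU_i$ is smooth and compactly supported. Therefore
\begin{equation}\label{ibp}
\int_X\chi(\rho/\eps)\,\rho^p\big(\eta D_i+\la\nabla\eta,U_i\ra\big)=-\int_X\eta\,\frac\rho\eps\,\chi'(\rho/\eps)\,\rho^p\la Be,U_i\ra .
\end{equation}
Take first $i=0$ and $\eta=\zeta^2$. By (\ref{ph}) we have $\la Be,U_0\ra\le0$, so the right side is non-negative. We also have $D_0\le4n+8-|B|^2$ and $|U_i|=O(|B|)$. Applying Young's inequality and letting $\eps\to0$, we get
\begin{equation}\label{cacc}
\int_X\zeta^2\rho^p|B|^2\le K_n\int_X(\zeta^2+|\nabla\zeta|^2)\rho^p ,
\end{equation}
with $K_n$ depending only on $n$.

Now take any $i$ and $\eta=\varphi$. The right side of (\ref{ibp}) is bounded in absolute value by a constant times $\int_{\{\eps\le\rho\le2\eps\}}\varphi\rho^p|B|^2$, which tends to $0$ by (\ref{cacc}). Thus
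$$\int_X\varphi\,\rho^pD_i=-\int_X\la\nabla\varphi,\rho^pU_i\ra .$$
By (\ref{cacc}) again, both integrands are integrable on $\Omega\times X$. The locally integrable field $W=\int_\Omega\rho^pU_i$ is $G$-invariant by (\ref{lamp}). Since the translates of $\nabla\varphi$ sum to zero, $\int_X\la\nabla\varphi,W\ra=0$. This proves the assertion.

\step{3rd}{Almost every $f_\omega$ lies in some $\VV_\xi$.}

The function $\int_\Omega\rho^p\mathcal Q$ on $X$ is non-negative and $G$-invariant, and its integral against $\varphi$ is zero. Hence, for almost every $\omega$, $\mathcal Q$ vanishes on the open set $\{\rho>0\}$. On this set Lemma \ref{boch} gives $s=\tau=0$, $w=0$, $S=0$ and $h_a=h$. In particular $U_1$ vanishes identically there, so
$$0=D_1=12-12|h|^2 .$$
Thus $|h|=1$, and $D_0=4n+8-(8+|C|^2)-4n=-|C|^2$. The second step, with $i=0$, now shows that $C=0$ and $D_0=0$ for almost every $\omega$.

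Fix such an $\omega$. Constants lie in every $\VV_\xi$, so assume that $f_\omega$ is not constant. The gradient of $\log\rho$ is the unit vector $h$. Hence the continuous function $\rho$ cannot reach $0$ along a path of finite length, and $\rho>0$ everywhere. Put $\ell=\log\rho-\log\rho(o)$. As $U_0=-\nabla\ell$, the equation $D_0=0$ says that $\Delta\ell=-p$.

Since $|\nabla\ell|=1$, the gradient line $x(t)$ of $\ell$ with $x(0)=o$ is a geodesic, and $\ell(x(t))=t$. Let $\xi$ be its forward endpoint. From $\ell(x)\ge t-d(x,x(t))$ we get $\ell+\beta_\xi\ge0$. This non-negative function is harmonic and vanishes at $o$, so it is zero, and $h=v_\xi$. We have shown that $v_\xi\in\HH$, $Be=v_\xi$, $Be_a=-I_av_\xi$ and $C=0$. This means that $f_\omega\in\VV_\xi$.\eop

\section{Proof of Theorem \ref{th2}}\label{s2}

Fix a bounded Borel fundamental domain $\mathcal D$ for $G$ in $X$. Consider the random walk $(x_N)$ in which $x_0$ is uniform in $\mathcal D$ and $x_{N+1}$ is uniform on the unit sphere around $x_N$. Given $x_0$, the law of $x_N$ is a mixture of uniform measures on spheres around $x_0$ of radius at most $N$, with weights independent of $x_0$. Liouville measure on the unit tangent bundle of $G\backslash X$ is invariant under the geodesic flow and under reversal of directions. So for every $G$-invariant Borel function $\Phi\ge0$ on $X\times X$,
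\begin{equation}\label{rev}
\EE\,\Phi(x_N,x_{N+1})=\EE\,\Phi(x_0,x_1),\qquad \EE\,\Phi(x_0,x_N)=\EE\,\Phi(x_N,x_0).
\end{equation}
Part (a) of the next lemma is a standard martingale estimate; for cocycles it appears in \cite{LP}.

\begin{Lem}\label{walk}
{\rm(a)} Let $F$ be a non-constant continuous map from $X$ to an $L^p$-space, having the mean value property on spheres, and such that $\|F(x)-F(y)\|$ is $G$-invariant. There is $c>0$ such that $\EE\|F(x_N)-F(x_0)\|^p\ge cN$ for all $N$.

{\rm(b)} There is a constant $K$ such that, for all $\xi\in\partial X$, $\phi\in\VV_\xi$ and $N\ge1$,
$$\big(\EE|\phi(x_N)-\phi(x_0)|^p\big)^{1/p}\le KN^{1/p}\,|\nabla\phi(o)| .$$
\end{Lem}

\pf (a) Recall that $p$ is even. There is $c'>0$ with $(a+b)^p\ge a^p+pa^{p-1}b+c'b^p$ for all real $a,b$. Apply this pointwise to $a=F(x_N)-F(x_0)$ and $b=F(x_{N+1})-F(x_N)$, and integrate. The middle term has expectation zero by the mean value property. By induction and (\ref{rev}), the inequality holds with $c=c'\,\EE\|F(x_1)-F(x_0)\|^p$. If $c$ were zero, $F$ would agree at any two points at distance $1$, and would be constant.

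(b) Let $x:[0,t]\to X$ be a unit speed geodesic, and let $\beta(s)=\beta_\xi(x(s))$ attain its minimum at $s_0$. The Hessian bound on $\beta_\xi$ gives $(\exp\beta)''\ge\exp\beta$, whence $\exp\beta(s)\ge\exp\beta(s_0)\cosh(s-s_0)$. We have $\int_\R ds/\cosh s<4$, and $\beta$ is $1$-Lipschitz. So (\ref{grad}) yields
$$|\phi(x(t))-\phi(x(0))|^p\le4^p|\nabla\phi(x(s_0))|^p\le12^p\sum_{i=0}^{\lfloor t\rfloor}|\nabla\phi(x(i))|^p .$$
Average over the initial direction. As $|\nabla\phi|^p$ is harmonic, the right side has average at most $12^p(t+1)|\nabla\phi(x(0))|^p$. Finally, by (\ref{grad}), $|\nabla\phi|$ is bounded on $\mathcal D$ by a fixed multiple of $|\nabla\phi(o)|$.\eop

The following lemma is due to Nishikawa \cite[Proposition 2.10]{Nis}. We include a short proof.

\begin{Lem}\label{nish}
The group $\Sp(n,1)$ acts properly on an $L^p$-space.
\end{Lem}

\pf Let $\Sp(n,1)=\mathsf{KAN}$ be an Iwasawa decomposition with $\mathsf K$ fixing $o$. Parametrize $\mathsf A=\{a_t\}$ so that conjugation by $a_t$ multiplies $\mathsf N/[\mathsf N,\mathsf N]\cong\R^{4n-4}$ by $\exp(t)$. Its Jacobian on $\mathsf N$ is then $\exp(pt)$. Consequently, left translation is isometric for the $L^p(\mathsf K)$-norm on the functions $v:\Sp(n,1)\to\R$ satisfying $v(ga_t\nu)=\exp(-t)v(g)$ for all $t\in\R$, $\nu\in\mathsf N$. Call this representation $(\pi,E)$.

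Choose a non-zero continuous homomorphism $\chi:\mathsf N\to\R$ and define $\phi(\nu a_to)=\chi(\nu)$. Then $\phi(\nu x)=\chi(\nu)+\phi(x)$ and $\phi(a_tx)=\exp(t)\phi(x)$. Some element of $\mathsf K$ centralizes $\mathsf A$ and acts by $-1$ on $\mathsf N/[\mathsf N,\mathsf N]$. It fixes $\mathsf Ao$ pointwise and sends $\phi$ to $-\phi$. So the $\mathsf N$-invariant function $\Delta\phi$ vanishes on $\mathsf Ao$, and $\phi$ is harmonic.

The formula $F(x)(g)=\phi(g^{-1}x)-\phi(g^{-1}o)$ defines a map $F:X\to E$ with $F(gx)=\pi(g)F(x)+F(go)$. Thus $g\mapsto F(go)$ is a cocycle, and $F$ is unbounded by Lemma \ref{walk}(a). Moreover $\|F(x)\|^p$ is the mean of the subharmonic function $\phi^p$ over the sphere around $o$ through $x$. It is therefore a non-decreasing function of $d(o,x)$, so it tends to infinity.\eop

We come to the obstruction for wreath products.

\begin{Prop}\label{obst}
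Let $H$ be a cyclic group with generator $\lambda_0$. For every affine isometric action of $\Gamma=H\wr G$ on $E=L^p(\Omega)$, the set $\{g\lambda_0g^{-1}\cdot0:g\in G\}$ is bounded.
\end{Prop}

\pf Write $\gamma\cdot v=\pi(\gamma)v+b(\gamma)$, with $\pi$ of the form (\ref{lamp}). Let $\pi^+$ be the representation obtained by replacing $j_\gamma$ with $|j_\gamma|$. Choose F\o lner sets $F_k$ in the abelian group $\Lambda=H^{(G)}$, and let $P_k$, $P_k^+$ be the averages of $\pi(\lambda)$, $\pi^+(\lambda)$ over $\lambda\in F_k$. By the mean ergodic theorem they converge strongly to projections $P$, $P^+$ onto the respective $\Lambda$-invariant vectors. The limits do not depend on the F\o lner sets. As $\Lambda$ is normal, they commute with $\pi(\Gamma)$ and $\pi^+(\Gamma)$ respectively.

The cocycle $Pb$ satisfies $Pb(g\lambda_0g^{-1})=\pi(g)Pb(\lambda_0)$, which is bounded. So we may replace $b$ by $b-Pb$ and assume that $Pb=0$.

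Apply Proposition \ref{rigid} to the action of $G$. This gives $f:X\to E$; define $\rho:X\to E$ by $\rho(x)(\omega)=|\nabla f_\omega(x)|$. By the definition of $\VV_\xi$ and (\ref{grad}), each derivative of $f_\omega$ or $|\nabla f_\omega|$ is locally bounded by a fixed multiple of $\rho(o)(\omega)$. Also $\rho(o)\in E$, since $f$ has finite energy. So $f$ and $\rho$ are smooth $E$-valued maps.

We shall prove that $f$ is constant. This suffices: its value $v_0$ is then fixed by $G$, so $\|g\lambda_0g^{-1}\cdot v_0-v_0\|$ does not depend on $g$.

Note first that $Pf(gx)=\pi(g)Pf(x)$ for $g\in G$, because $Pb=0$. So $Pf$ is bounded and harmonic, and by Lemma \ref{walk}(a) it is constant.

\step{1st}{The boundary point is constant along $\Lambda$-orbits wherever $P^+\rho(o)>0$.}

Put $\bar\rho=P^+\rho$. By (\ref{grad}) we have $\Delta\rho=(1-p)\rho$ and $|\nabla\rho|=\rho$. As $P^+$ is a positive operator, $\Delta\bar\rho=(1-p)\bar\rho$ and $|\nabla\bar\rho|\le\bar\rho$. The smooth $G$-invariant function $x\mapsto\int_\Omega\bar\rho(x)^p$ therefore has Laplacian
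$$p(p-1)\int_\Omega\bar\rho^{\,p-2}\big(|\nabla\bar\rho|^2-\bar\rho^2\big)\le0 .$$
Since $G\backslash X$ is compact, this Laplacian is zero. Hence $|\nabla\bar\rho(o)|=\bar\rho(o)$ almost everywhere.

Let $\Omega_1=\{\bar\rho(o)>0\}$. Define $u:\Omega\to T_oX$ to be the unit vector $\nabla\bar\rho(o)/\bar\rho(o)$ on $\Omega_1$, and $0$ elsewhere. Both $\Omega_1$ and $u$ are $\Lambda$-invariant, and multiplication by a bounded $\Lambda$-invariant function commutes with $P^+$. So the non-negative function
$$z=1_{\Omega_1}\rho(o)-\la u,\nabla\rho(o)\ra$$
satisfies $P^+z=0$. The functional $v\mapsto\int v\,\bar\rho(o)^{p-1}$ is $\pi^+(\Lambda)$-invariant, so it takes the same value at $z$ and at $P^+z$. It follows that $z=0$.

Thus, for almost every $\omega\in\Omega_1$, we have $f_\omega\in\VV_{\xi(\omega)}$, where $\xi(\omega)$ is the endpoint of the ray from $o$ with direction $u(\omega)$. This point depends only on the $\Lambda$-orbit of $\omega$.

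\step{2nd}{There are numbers $\eps_k\to0$ such that, for all $N\geq1$,}
\begin{equation}\label{small}
\big(\EE\|P_k(f(x_N)-f(x_0))\|^p\big)^{1/p}\le\eps_kN^{1/p}.
\end{equation}

The function $(P_kf)_\omega$ is the average of the functions $j_\lambda(\omega)f_{\lambda^{-1}\omega}$, $\lambda\in F_k$. Put
$$r_k=|\nabla(P_kf)(o)|\ \text{ on }\Omega_1,\qquad r_k=P_k^+\rho(o)\ \text{ on }\Omega\setminus\Omega_1 .$$
For $\omega\in\Omega_1$, the first step shows that $(P_kf)_\omega$ lies in the vector space $\VV_{\xi(\omega)}$, and we apply Lemma \ref{walk}(b) to it. For $\omega\notin\Omega_1$, we apply Lemma \ref{walk}(b) to each term of the average and use Minkowski's inequality. In both cases
$$\EE|(P_kf)_\omega(x_N)-(P_kf)_\omega(x_0)|^p\le K^pN\,r_k(\omega)^p .$$
So (\ref{small}) holds with $\eps_k=K\|r_k\|$. In the norm of $L^p$, $\nabla(P_kf)(o)$ converges to $\nabla(Pf)(o)=0$, and $P_k^+\rho(o)$ converges to $\bar\rho(o)$, which vanishes off $\Omega_1$. Hence $\eps_k\to0$.

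\step{3rd}{$f$ is constant.}

Here we use that lamps near one end of the walk commute with lamps near the other end. Fix $k$. For $x\in g\mathcal D$, let $M_x:E\to E$ be the average of the affine isometries $g\lambda g^{-1}$, $\lambda\in F_k$. Its linear part $L_x=\pi(g)P_k\pi(g)^{-1}$ has norm at most $1$. By equivariance and boundedness of $\mathcal D$, there is a constant $R_k$ with $\|f(x)-M_xf(x)\|\le R_k$ for all $x\in X$.

The maps $M_x$ commute with each other. So for every $v\in E$,
$$(1-L_x)(v-M_yv)=v-M_xv-M_yv+M_xM_yv=(1-L_y)(v-M_xv).$$
Using this with $v=f(x)$, we get
$$(1-L_x)(1-L_y)\big(f(y)-f(x)\big)=(1-L_x)\big(f(y)-M_yf(y)\big)-(1-L_y)\big(f(x)-M_xf(x)\big).$$
The right side has norm at most $4R_k$. Since $1=(1-L_x)(1-L_y)+L_x+(1-L_x)L_y$, it follows that
$$\|f(y)-f(x)\|\le4R_k+\|L_x(f(y)-f(x))\|+2\|L_y(f(y)-f(x))\| .$$
Take $(x,y)=(x_0,x_N)$. The function $\Phi(x,y)=\|L_x(f(y)-f(x))\|^p$ is $G$-invariant, and $L_{x_0}=P_k$. So (\ref{rev}) and (\ref{small}) give
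$$\big(\EE\|f(x_N)-f(x_0)\|^p\big)^{1/p}\le4R_k+3\eps_kN^{1/p}.$$
Letting $N\to\infty$ and then $k\to\infty$, we find that $\EE\|f(x_N)-f(x_0)\|^p=o(N)$. By Lemma \ref{walk}(a), $f$ is constant.\eop

We can now prove Theorem \ref{th2}. Let $G$ and $H$ be as in its statement, and let $G_0$ be a torsion-free subgroup of finite index in $G$ (Selberg's lemma). By Lemma \ref{nish}, $G\in\PL^{4n+2}$. For $q>4n+2$ we have $H\in\PL^2\subset\PL^q$, so Theorem \ref{th1} puts $H\wr G$, and hence $G$, in $\PL^q$. On the other hand, $H\wr G$ contains $H_0\wr G_0$ for a non-trivial cyclic group $H_0$, so $H\wr G\notin\PL^{4n+2}$ by Proposition \ref{obst}. Finally, let $G$ act by affine isometries on an $L^t$-space, with $1\le t<4n+2$. The construction and the claim of Section \ref{s1} give an action of $(\Z/2\Z)\wr G_0$ on an $L^{4n+2}$-space whose cocycle satisfies
$$\|g\cdot0\|^t\le\mathrm{const}\cdot\|c(g\lambda_0g^{-1})\|^{4n+2}\qquad(g\in G_0).$$
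By Proposition \ref{obst} the right side is bounded. Thus {\it every affine isometric action of $G$ on an $L^t$-space has bounded orbits}. In particular neither $G$ nor $H\wr G$ belongs to $\PL^t$.\eop

\section{Critical exponents}\label{cons}

For a locally compact group $G$, let $p_G$ be the infimum of the $p\ge1$ for which $G$ has a continuous affine isometric action on an $L^p$-space with unbounded orbits. Define $p'_G$ in the same way with proper actions, and set $\inf\emptyset=\infty$. These are the critical exponents of \cite{MS}, except that $p<1$ is also allowed there. Since $G$ and $H$ embed in $H\wr G$, Theorem \ref{th1} and Yu's theorem \cite{Yu} give:

\begin{Cor}
For all countable groups $G$ and $H$, we have $p'_{H\wr G}=\max(p'_H,p'_G)$. In particular, a wreath product of two hyperbolic groups acts properly on an $L^p$-space for all large $p$.\hfill$\square$
\end{Cor}

The problem of computing $p_G$ and $p_G'$ goes back to Gromov \cite[\S6.D$_3$]{Gro}. For $G=\Sp(n,1)$, the bounds recorded in \cite{MS} are $2<p_G\le4n+2$, the upper one being due to Pansu \cite{Pan}. It is proved in \cite[Theorem 5]{MS} that a connected semisimple Lie group has the same two exponents as each of its lattices. So the last paragraph of Section \ref{s2} yields:

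\begin{Cor}
Let $2\le n\le7$, and let $G$ be $\Sp(n,1)$ or any lattice in it. Then $p_G=p'_G=4n+2$.\hfill$\square$
\end{Cor}

Marrakchi and de la Salle ask in \cite[Section 3]{MS} whether their theorem, quoted in Section \ref{s1}, remains true for $r=p$. They also ask whether $\psi$ can at least be realized by an action on $L^p$ whose linear part comes from a measure-preserving action. By Lemma \ref{nish} and the next corollary, both answers are negative.

\begin{Cor}
Let $G$ be a cocompact lattice in $\Sp(n,1)$, where $2\le n\le7$. An affine isometric action of $G$ on $L^{4n+2}(\Omega)$ whose linear part comes from a measure-preserving action on $\Omega$ has bounded orbits.
\end{Cor}

\pf We may assume that $G$ is torsion-free. Let $p=4n+2$, take $f$ from Proposition \ref{rigid}, and put $\rho=|\nabla f_\omega|$ and $\theta(t)=t/(1+t)$. As the measure is preserved, the function $\int_\Omega\theta(\rho^p)$ on $X$ is $G$-invariant. By (\ref{grad}) and dominated convergence it is $C^2$, with Laplacian $p^2\int_\Omega\theta''(\rho^p)\rho^{2p}\le0$. This must vanish, since $G\backslash X$ is compact. So $\rho=0$, and the constant value of $f$ is a fixed point.\eop

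The hypothesis $n\le7$ was used only for the sign of the coefficient $14-2n$ in (\ref{sos}). We do not know whether Theorem \ref{th2} holds for $n\ge8$, nor whether $\PL^p$ is closed under wreath products for any $p>2$.

\end{document}
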